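# Partial regularity of cracks and voids in linearized elasticity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the crack of a Griffith minimizer in $\mathbb R^n$ is a $C^{1,\gamma}$ hypersurface outside a closed set of dimension less than $n-1$, and that the strain is locally in $L^p$ for some $p>2$. No topological assumption is made on the crack. We prove the same for the model of stress-driven rearrangement instabilities (SDRI), in which cracks and voids coexist under a volume constraint. There the regular part is locally one graph, or two ordered graphs that may touch. Both the elastic and the surface energy may be anisotropic and inhomogeneous.

## 1. Introduction

### Setting

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be open, and write $\mathcal H=\mathcal H^{n-1}$. A *configuration* $(A,u)$ consists of a set $A\subset\Omega$ of locally finite perimeter (the material) and a displacement $u\in GSBD^2_{\rm loc}(\Omega)$ that vanishes on the void $\Omega\setminus A$. Put
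$$\mu=\mathcal H\llcorner\partial^*A+2\,\mathcal H\llcorner(J_u\cap A^{(1)}),\qquad K=\operatorname{spt}\mu\subset\Omega,$$
and let $N$ be a unit normal, defined $\mu$-a.e. With $e(u)$ the symmetric gradient, the energy is
$$F(A,u;O)=\int_OQ(x,e(u))\,dx+\int_O\varphi(x,N)\,d\mu .$$
We often write $F(O)$. We assume, for some $\lambda\ge1$ and $\alpha\in(0,1]$:

* **(H1)** $Q(x,\cdot)$ is a quadratic form on symmetric matrices, with $\lambda^{-1}|\xi|^2\le Q(x,\xi)\le\lambda|\xi|^2$.
* **(H2)** $\varphi(x,\cdot)$ lies in a family $\mathcal N$ of norms that is compact in $C^2(\mathbb S^{n-1})$. Each norm in $\mathcal N$ is elliptic: its Hessian at $\nu\ne0$ is positive definite on $\nu^\perp$.
* **(H3)** $|Q(x,\xi)-Q(y,\xi)|+|\varphi(x,\nu)-\varphi(y,\nu)|\le\lambda|x-y|^\alpha$ when $|\xi|=|\nu|=1$.

In the *void model* all configurations are admissible. In the *Griffith model* only $A=\Omega$ is admissible, and $\varphi=|\cdot|/2$ gives the classical energy $\int Q(x,e(u))+\mathcal H(J_u)$.

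A *competitor* in an open set is an admissible configuration that agrees with $(A,u)$ outside a compact subset of it. We call $(A,u)$ an *almost-minimizer* with gauge $\omega$ if
$$F(A,u;B(x,r))\le F(A',u';B(x,r))+\omega(r)r^{n-1}$$
for all competitors in all balls $B(x,r)\Subset\Omega$ with $r\le r_0$. Here $\omega$ is nondecreasing and $\omega(0+)=0$. We may and do assume $\omega(r)\ge r^\alpha$. We say that $u$ is *in equilibrium* if the inequality holds without the error term whenever $A'=A$.

### Previous results

For the scalar Mumford–Shah functional, partial regularity in every dimension is due to Ambrosio, Fusco and Pallara [AFP]. Higher integrability in every dimension is due to De Philippis and Figalli [DF].

For the Griffith energy, the following was known.

* In every dimension, the crack is essentially closed and Ahlfors regular [CCI, CC, FLS2]. It is also uniformly rectifiable, by Labourie [La].
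* In the plane, Babadjian, Iurlano and Lemenant [BIL] proved partial regularity for connected cracks. Friedrich, Labourie and Stinson [FLS1, FLS3] removed connectedness and showed that the singular set has dimension less than one.
* In higher dimensions, Labourie and Lemenant [LL1] proved $\varepsilon$-regularity under the hypothesis that the crack separates the ball.

Partial regularity for $n\ge3$ is recorded as open in [LLN]. There are two known obstacles. Inner variations involve the full gradient, which the energy does not control. There is also no coarea formula with which to fill the holes of the crack, and its substitute, the piecewise Korn inequality, is available only in the plane.

For voids and films, regularity was known in the plane under graph or star-shapedness constraints [FFLM1, FFLM2]. In $\mathbb R^n$, existence was proved by Crismale and Friedrich [CF] and by Kholmatov and Piovano [KP]. The latter also obtain density estimates and list further regularity as an open direction.

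### Results

Write $x=(x',x_n)$, let $D_\rho$ be the ball of radius $\rho$ in $\mathbb R^{n-1}$, and put $Z_\rho=D_\rho\times(-\rho,\rho)$. Let $\gamma=\min\{\alpha/8,1/24\}$.

**Definition.** Let $x\in K$ and $B(x,5s)\subset\Omega$. The ball $B(x,s)$ is *regular* if, in some orthonormal coordinates centred at $x$, there are functions $f^-\le f^+$ on $D_{3s}$ with
$$|f^\pm|\le s/4,\qquad|\nabla f^\pm|\le1,\qquad[\nabla f^\pm]_{C^{0,\gamma}}\le s^{-\gamma},$$
such that one of the following holds in $Z_{3s}$, with $A$ understood up to null sets:

1. $A=\{x_n<f^-\}$, and $K$ is the graph of $f^-$;
2. $A=\{x_n<f^-\}\cup\{x_n>f^+\}$, and $K$ is the union of the two graphs.

In the Griffith model this means that $K$ is a single $C^{1,\gamma}$ graph. The *singular set* $\Sigma$ consists of the points of $K$ that lie in no regular ball. It is relatively closed.

**Theorem 1.** *Let $(A,u)$ be an almost-minimizer in either model, with gauge $\Lambda r^\alpha$. There is $\delta=\delta(n,\lambda,\alpha,\mathcal N)>0$ such that*
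$$\dim_H\Sigma\le n-1-\delta .$$
*If $u$ is in equilibrium, then $e(u)\in L^p_{\rm loc}(\Omega)$ for every $p<2+2\delta$.*

This applies in particular to the minimizers of the Griffith Dirichlet problem in $\mathbb R^3$. It follows from an $\varepsilon$-regularity theorem.

**Theorem 2.** *Let $(A,u)$ be an almost-minimizer with gauge $\Lambda r^\alpha$, and let $\tau\in(0,1/4)$. There are $\varepsilon,c,r_*>0$, with $\varepsilon,c$ depending only on $\tau,n,\lambda,\alpha,\mathcal N$, such that the following holds. Suppose that $x\in K$, $B(x,r)\subset\Omega$, $r\le r_*$, and that a slab $P=\{z:|(z-x)\cdot\nu|\le\varepsilon r\}$, with $|\nu|=1$, satisfies*
$$K\cap B(x,r)\subset P,\qquad\int_{B(x,r)\setminus P}|e(u)|^2\le\varepsilon r^{n-1}.$$
*Then there is a set $\Pi$, empty or an affine $(n-2)$-plane, such that $B(z,cr)$ is regular for every $z\in K\cap B(x,r/2)$ with $\operatorname{dist}(z,\Pi)\ge\tau r$.*

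The plane $\Pi$ is an axis of the relative rotation of the two sides of the crack.

**Theorem 3.** *Let $\Omega$ be bounded. Suppose that $(A,u)$ has finite energy and minimizes $F(\cdot\,;\Omega)$ in the void model among competitors with $|A'|=|A|$. Then both conclusions of Theorem 1 hold, with $\alpha/n$ in place of $\alpha$.*

If $(A,u)$ solves the SDRI problem of [KP] with mismatch strain $e(u_0)$, then $(A,(u-u_0)1_A)$ is such a minimizer. So Theorem 3 applies to every SDRI minimizer whose coefficients satisfy (H1)–(H3), in both the wetting and dewetting regimes. All results here are interior. We do not treat the contact with the substrate or non-elliptic surface tensions.

### Method

We never fill the holes of the crack. The proof has four main steps.

1. Small tilt and small elastic energy trap $K$ between two Lipschitz envelopes. Korn's inequality holds outside them.
2. The material between the envelopes has superlinearly small volume.
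3. Projection in a slightly oblique direction bounds the area of $K$ from below, with an error of lower order than the excess.
4. A single blow-up linearizes the surface and elastic problems together.

Harnack's inequality then handles the opening of a crack into a void.

Lipschitz approximation and linearization by energy comparison come from the theory of elliptic integrands [Bo, SS]. Projected holes were estimated by slicing in [LL2], and a normalized jump is tracked in [Da, FLS1]. The porosity argument follows the scheme of [Da, DF]. Pairs of touching graphs appear, for a scalar problem, in [CK].

## 2. Preliminaries

Constants $c,C$ depend only on $n,\lambda,\alpha,\mathcal N$ unless stated otherwise. Upper bounds on radii may also depend on $\omega$ and $r_0$. A *rigid motion* is an affine map $a$ with $e(a)=0$, and we put $\|a\|=\sup_{B_1}|a|$. We pass to subsequences without comment.

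We use the standard theory of sets of finite perimeter and of $GSBD$ [AFP, DM], including gluing along sets of finite perimeter. We also use three known facts.

**(K) Korn's inequality.** It holds on balls and spherical caps, and uniformly on the domains $U=Z_3\cap\{\pm(x_n-f(x'))>0\}$ with $f$ 1-Lipschitz and $|f|\le1/4$. Precisely, if $u\in H^1_{\rm loc}(U)$ and $e(u)\in L^2(U)$, then $u$ has an extension $v\in H^1(Z_3)$ with
$$\|v-a\|_{H^1(Z_3)}\le C\|e(u)\|_{L^2(U)}$$
for some rigid motion $a$. Indeed, these domains are uniformly bi-Lipschitz to a half-cylinder, so they are John domains [ADM] and extension domains with uniform constants.

**(S) Small jump sets** [CCS]. If $O$ is a bounded Lipschitz domain and $u\in GSBD^2(O)$, there is $v\in H^1(O)$ with
$$\|e(v)\|_{L^2}\le C_O\|e(u)\|_{L^2},\qquad|\{u\ne v\}|\le C_O\,\mathcal H(J_u)^{n/(n-1)}.$$

**(E) Elliptic estimates** (see [ADN]). Weak solutions of the elasticity system with Hölder coefficients satisfy local bounds $\sup|e(v)|\le C\|e(v)\|_{L^2}$. These hold in the interior and up to a traction-free $C^{1,\gamma}$ boundary.

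### Density bounds

Versions of the next lemma are in [CCI, FLS2, KP]. We include the argument, which goes back to [DCL], to cover both models and arbitrary gauges.

**Lemma 2.1.** *For an almost-minimizer with any gauge there is $r_1>0$ such that, whenever $B(x,r)\subset\Omega$ and $r\le r_1$,*
$$F(B(x,r))\le C_0r^{n-1},\qquad\text{and}\qquad\mu(B(x,r))\ge C_0^{-1}r^{n-1}\ \text{ if }x\in K.\tag{2.1}$$

*Proof.* For the upper bound, fill a slightly smaller ball with material and set $u=0$ there.

We claim that there is $C_1$ such that for each $\tau\in(0,1/2)$ there is $\eta>0$ with the following property. If $r\le\eta$, $\mu(B_r)\le\eta r^{n-1}$ and $\omega(r)r^{n-1}\le\eta F(B_r)$, then
$$F(B_{\tau r})\le C_1\tau^nF(B_r).\tag{2.2}$$

Take counterexamples with $\eta\to0$, rescale them to $B_1$, and put $\epsilon_k=F_k(B_1)$. Then $\mu_k(B_1)^{n/(n-1)}=o(\epsilon_k)$. By the relative isoperimetric inequality, either the material or the void has volume $o(\epsilon_k)$ in $B_1$. In the first case, removing the material from a suitable $B_\rho$ gives $F_k(B_{1/2})=o(\epsilon_k)$, a contradiction.

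In the second case take $v_k$ from (S). The set $X_k=(B_1\setminus A_k)\cup\{u_k\ne v_k\}$ has volume $o(\epsilon_k)$. For suitable rigid motions $a_k$, we have $(v_k-a_k)/\sqrt{\epsilon_k}\rightharpoonup v$ in $H^1$, with $\|v\|_{H^1}\le C$. The forms $Q_k$ converge to a constant form $Q$.

Choose $\rho\in(3/4,1)$ such that $\mathcal H(X_k\cap\partial B_\rho)=o(\epsilon_k)$ and the weak limit of $\epsilon_k^{-1}|e(v_k)|^2dx$ does not charge $\partial B_\rho$. Let $\tilde v\in v+C_c^\infty(B_{3/4})$. Fill $B_\rho$ with material and use there the displacement $\chi(a_k+\sqrt{\epsilon_k}\tilde v)+(1-\chi)v_k$, where $\chi\in C_c^\infty(B_\rho)$ is a cutoff. Letting $k\to\infty$ and then $\{\chi=1\}\uparrow B_\rho$ gives
$$\limsup\epsilon_k^{-1}F_k(B_\rho)\le\int_{B_\rho}Q(e(\tilde v)).$$
On the other hand, $\liminf\epsilon_k^{-1}F_k(O)\ge\int_OQ(e(v))$ for every Borel set $O\subset B_1$. So $v$ solves the elasticity system in $B_{3/4}$, and
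$$\limsup\epsilon_k^{-1}F_k(B_\tau)\le\int_{B_\tau}Q(e(v))\le C\tau^n.$$
This proves (2.2).

Put $\Theta(r)=r^{1-n}F(B(x,r))$ and fix $\tau$ with $C_1\tau\le1/2$. If $\Theta(r)\le\eta_1:=c\eta$, then
$$\Theta(\tau r)\le\max\{\Theta(r)/2,\ \tau^{1-n}\omega(r)/\eta\}.$$
For small $r$ this can be iterated, and it gives $\Theta(s)\to0$ as $s\to0$. That is false at $\mu$-a.e. $x$. By approximation, $\Theta(r)\ge\eta_1$ for all $x\in K$ and all small $r$.

Finally, choose $\tau'$ so small that (2.2) and the upper bound would give $\Theta(\tau'r)<\eta_1$. For small $r$, this forces $\mu(B(x,r))>\eta(\tau')r^{n-1}$. ∎

It follows that $K=\partial^*A\cup(J_u\cap A^{(1)})$ in $\Omega$, up to an $\mathcal H$-null set. By (S), $u\in H^1_{\rm loc}(\Omega\setminus K)$. Each component of $\Omega\setminus K$ is either material or void.

### Normalization

Fix $R=25$. Let $\mathcal M(\kappa)$ be the class of configurations in $B_R$ such that:

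* the coefficients $Q,\varphi$ are independent of $x$;
* (H1), (H2) and (2.1) hold, the last in all sub-balls, with fixed enlarged constants and a fixed enlarged family of norms;
* in each $B(z,s)\subset B_R$, the energy exceeds that of any competitor by at most $\kappa s^{n-1}$.

We use the same terminology in balls of other radii.

Consider an almost-minimizer, a ball $B(x,r)\subset\Omega$ with $r\le r_1$, and a unit vector $\nu$. Let $T$ map $e_n^\perp$ isometrically onto $\nu^\perp$, with $Te_n=\nabla_\nu\varphi(x,\nu)/\varphi(x,\nu)$. Then $|\det T|=1$, $T^T\nu=e_n$, and $\|T^{\pm1}\|\le L$ for a constant $L$.

Put $\ell=r/(RL)$. Pull back by $z\mapsto x+\ell Tz$, replacing $u$ by $\ell^{-1/2}T^Tu(x+\ell Tz)$. This preserves rigid motions and turns the strain into $\ell^{1/2}T^Te(u)T$. Freeze the coefficients at $x$ and divide the rescaled energy by $\varphi(x,\nu)$.

By (H3) and (2.1), the result lies in $\mathcal M(C\omega(r))$. It is *adapted*, meaning that the new norm satisfies $\varphi(e_n)=1$ and $\nabla\varphi(e_n)=e_n$. For an adapted norm, ellipticity gives, for unit vectors $N$ and all $p\in\mathbb R^{n-1}$,
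$$c|N'|^2\le\psi(N):=\varphi(N)-|N_n|\le C|N'|^2,\qquad0\le\varphi(-p,1)-1\le C|p|^2.\tag{2.3}$$
Using an orthogonal $T$ and $\ell=r/R$ also gives an element of $\mathcal M(C\omega(r))$, which need not be adapted.

For a sequence $(A_k,u_k)\in\mathcal M(\kappa_k)$ we may assume that the coefficients converge, that $\mu_k\rightharpoonup\mu_\infty$, and that $K_k\to K_\infty$ locally in the Hausdorff sense. By (2.1), $\mu_\infty$ is Ahlfors regular with support $K_\infty$, and is comparable to $\mathcal H\llcorner K_\infty$. In particular $|K_\infty|=0$.

**Lemma 2.2 (elimination).** *Let $\kappa_k\to0$, let $B\subset B_R$ be an open ball, and let $M\supset K_\infty$ be relatively closed with $|M|=0$. Then $K_\infty\cap B=\emptyset$ if either*

1. *$|A_k\cap B|\to0$, or*
2. *$|B\setminus A_k|\to0$ and $u_k-a_k\to0$ in $H^1_{\rm loc}(B\setminus M)$ for some rigid motions $a_k$.*

*Proof.* Suppose that $x\in K_\infty\cap B$. Choose $B'=B(x,\rho)\Subset B$ with $\mathcal H(M\cap\partial B')=0$. Cover $M\cap\partial B'$ by finitely many small open balls of total perimeter less than $\eta$, and call their union $Y$.

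For a slightly larger concentric ball $B''$, the compact set $H=\overline{B''}\setminus(B'\cup Y)$ misses $M$. For large $k$, a fixed neighbourhood of $H$ misses $K_k$. It is void in case 1 and material in case 2.

In case 1, remove the material from $B'\cup Y$. In case 2, fill $B'\cup Y$ with material, use the displacement $a_k$ there, and interpolate between $a_k$ and $u_k$ on $H$ by a radial cutoff. In both cases all new surface lies in $\partial Y$. Hence $F_k(B')\le C\eta+o(1)$, which contradicts (2.1) for small $\eta$. ∎

## 3. Lipschitz envelopes

Define the *excess*
$$E(x,r,\nu)=r^{1-n}\Big(\int_{B(x,r)}|e(u)|^2+\int_{B(x,r)}|N\wedge\nu|^2\,d\mu\Big).$$

**Lemma 3.1.** *There is $\delta_0>0$ with the following property. Let $(A,u)\in\mathcal M(\delta_0)$, $z\in K$, $B(z,2s)\subset B_R$ and $E(z,2s,e_n)\le\delta_0$. Then $\operatorname{dist}(p,K)\le s/2$ whenever $p_n=z_n$ and $|p-z|=s$.*

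*Proof.* Otherwise, after rescaling, there is a sequence in $B_2$ with $\kappa_k\to0$, $E_k(0,2,e_n)\to0$ and $0\in K_\infty$, such that $B(p,1/2)\cap K_\infty=\emptyset$ for some $p$ with $|p|=1$ and $p_n=0$. Choose rigid motions $a_k$ with $u_k-a_k\to0$ in $H^1(B(p,1/3))$. We may assume that this ball is material for all $k$ or void for all $k$.

Let $q\in B_{1/4}\setminus K_\infty$ and $p^*=p+q_ne_n$. Choose $t<1/12$ with $B(q,3t)\cap K_\infty=\emptyset$. Choose rigid motions $b_k$ with $u_k-b_k\to0$ in $H^1(B(q,2t))$.

Fix a vector $w$ with $|w-(q-p^*)|<\eta<t$, so that $|w_n|<\eta$. By the area formula, the set of $y\in B(p^*,t)$ for which $[y,y+w]$ meets $K_k$ has volume at most
$$\int_{B_2}|N\cdot w|\,d\mu_k\le C\eta+o(1).$$
For small $\eta$ and large $k$, the remaining points form a set $Y_k$ with $|Y_k|\ge|B_t|/2$. In particular, $B(q,2t)$ and $B(p,1/3)$ are both material or both void.

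Integrate $e(u_k)w\cdot w$ along these segments. Since $b_k(y+w)\cdot w=b_k(y)\cdot w$, we obtain
$$\int_{Y_k}|(b_k-a_k)(y)\cdot w|\,dy\to0.$$
The function $(b_k-a_k)\cdot w$ is affine and $|Y_k|$ is bounded below, so this function tends to zero. As $w$ ranges over an open set, $\|b_k-a_k\|\to0$.

Thus Lemma 2.2 applies in $B_{1/4}$ with $M=K_\infty$, contradicting $0\in K_\infty$. ∎

For the rest of this section and the next, assume
$$(A,u)\in\mathcal M(\kappa),\qquad\kappa\le\delta_0,\qquad K\subset\{|x_n|\le b\},\qquad b\le1/4.\tag{3.1}$$
Let $G$ be the set of $y\in D_3$ such that
$$E(z,2|z'-y|,e_n)\le\delta_0\quad\text{for all }z\in K\text{ with }0<|z'-y|<6.$$
It is relatively closed.

**Lemma 3.2.** *If $E(0,R,e_n)\le\epsilon$ and $\epsilon$ is small, there are 1-Lipschitz functions $-b\le f^-\le f^+\le b$ on $D_3$ such that*
$$K\cap Z_3\subset\{f^-\le x_n\le f^+\},\qquad(y,f^\pm(y))\in K\ \text{ for }y\in G,$$
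$$|D_3\setminus G|+\int_{D_3}|\nabla f^\pm|^2\le C\epsilon.$$

*Proof.* Project the measure $|e(u)|^2dx+|N'|^2\mu$ from $B_R$ onto $\mathbb R^{n-1}$. On $D_3\setminus G$, the maximal function of the projection exceeds $c\delta_0$. Hence $|D_3\setminus G|\le C\epsilon$.

Let $y\in G$ and $z^0\in K\cap Z_3$. Given $z^i\in K$, put $s_i=|(z^i)'-y|$. Unless $s_i=0$, Lemma 3.1 gives $z^{i+1}\in K$ within $s_i/2$ of $(y,z_n^i)$. Then $s_{i+1}\le s_i/2$, and in the limit we find
$$(y,t)\in K\quad\text{with}\quad|t-z_n^0|\le|(z^0)'-y|.\tag{3.2}$$

Here and below we apply the lemma only when $0\in K$, which we include among its hypotheses. Every fibre of $K$ over $G$ is therefore nonempty. For $y\in G$, let $t^+(y)$ and $t^-(y)$ be the largest and smallest heights in the fibre. Set
$$f^+(x')=\min\Big\{b,\inf_{y\in G}\big(t^+(y)+|x'-y|\big)\Big\},\qquad f^-(x')=\max\Big\{-b,\sup_{y\in G}\big(t^-(y)-|x'-y|\big)\Big\}.$$
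By (3.2), these functions are ordered, enclose $K\cap Z_3$, and equal $t^\pm$ on $G$. Over $G$ their graphs have normal $\pm N$ a.e., so $\int_G|\nabla f^\pm|^2\le C\epsilon$. On $D_3\setminus G$ we use $|\nabla f^\pm|\le1$. ∎

## 4. Lower and upper bounds

Under (3.1), each of the two caps $B_R\cap\{\pm x_n>b\}$ is material or void. Let $S\subset\{+,-\}$ be the set of material sides, and let $m=\#S$.

**Lemma 4.1 (projection).** *Let $\rho\in[1,3]$. If $m=1$, then $\int_{Z_\rho}|N_n|\,d\mu\ge|D_\rho|$. If $m=2$, let $a^+\ne a^-$ be rigid motions and put*
$$\mathcal E=\|e(u)\|_{L^1(Z_3)}+\sum_\pm\|u-a^\pm\|_{L^1(Z_3\cap\{\pm x_n>1/2\})}.$$
*Then*
$$\int_{Z_\rho}|N_n|\,d\mu\ge2|D_\rho|-C\Big(\frac{\mathcal E}{\|a^+-a^-\|}\Big)^{1/3}.$$

*Proof.* If $m=1$, every vertical segment joining the caps meets $K$, and the area formula gives the claim.

Let $m=2$, $d=a^+-a^-$ and $0<t<1/2$. A rigid motion that vanishes on a hyperplane is zero. Hence there is
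$$\xi\in\{e_n,\ e_n+te_1,\dots,e_n+te_{n-1}\}$$
for which the affine function $l(y)=d(y,0)\cdot\xi$ satisfies $\sup_{D_1}|l|\ge ct\|d\|$.

Let $H$ be the set of $y\in D_{\rho-t}$ for which the segment $\{(y,0)+s\xi:|s|<1\}$ misses $K$. On a.e. such segment, $a^\pm\cdot\xi$ are constant and $u\cdot\xi$ has derivative $e(u)\xi\cdot\xi$. Comparing the averages over $s>1/2$ and $s<-1/2$ gives $\int_H|l|\le C\mathcal E$. Since $l$ is affine,
$$|\{y\in D_3:|l(y)|\le s\sup\nolimits_{D_1}|l|\}|\le Cs\qquad\text{for all }s>0.$$
It follows that $t\|d\|\,|H|^2\le C\mathcal E$.

For a.e. $y\in D_{\rho-t}\setminus H$, the segment either meets $J_u\cap A^{(1)}$ or crosses $\partial^*A$. In the latter case it crosses at least twice, because both ends are material. The area formula gives $\int_{Z_\rho}|N\cdot\xi|\,d\mu\ge2|D_{\rho-t}\setminus H|$. Since $|N\cdot\xi|\le|N_n|+t$,
$$\int_{Z_\rho}|N_n|\,d\mu\ge2|D_\rho|-Ct-C\Big(\frac{\mathcal E}{t\|d\|}\Big)^{1/2}.$$
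Take $t=(\mathcal E/\|d\|)^{1/3}$. If this number is at least $1/2$ the claim is trivial, and if it is zero let $t\to0$. ∎

Now assume also that $0\in K$, that the configuration is adapted, that $m\ge1$, and that $\kappa\le\epsilon$ and $E(0,R,e_n)\le\epsilon$ with $\epsilon$ small. Put
$$U^\pm=Z_3\cap\{\pm(x_n-f^\pm)>0\},\qquad W=(A\cap Z_3)\setminus\bigcup_{\sigma\in S}U^\sigma,\qquad w(\rho)=|W\cap Z_\rho|.$$
Thus $W$ is the material between the envelopes. For $\sigma\in S$, (K) extends $u|_{U^\sigma}$ to $v^\sigma\in H^1(Z_3)$ with $\|e(v^\sigma)\|_{L^2}^2\le C\epsilon$.

Set $\hat f^\pm=f^\pm$ in the void model, and $\hat f^+=\hat f^-=f^+$ in the Griffith model.

**Lemma 4.2 (comparison).** *The following holds for a.e. $\rho\in(1,3)$. For $\sigma\in S$, let $g^\sigma:D_\rho\to[-\frac12,\frac12]$ be Lipschitz and equal to $\hat f^\sigma$ near $\partial D_\rho$, with $g^+=g^-$ in the Griffith model. Let $\tilde u^\sigma\in H^1(Z_\rho)$ equal $v^\sigma$ near $\partial Z_\rho$. Put $U_g^+=\{x_n>\max_{\sigma\in S}g^\sigma\}$ and $U_g^-=\{x_n<\min_{\sigma\in S}g^\sigma\}$. Then*
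$$F(Z_\rho)\le\sum_{\sigma\in S}\Big(\int_{D_\rho}\varphi(-\nabla g^\sigma,1)+\int_{Z_\rho\cap U_g^\sigma}Q(e(\tilde u^\sigma))\Big)+Cw'(\rho)+C\kappa.$$

*Proof.* In $Z_\rho$ use the material $\bigcup_{\sigma\in S}U_g^\sigma$, with displacement $\tilde u^\sigma$ on $U_g^\sigma$. This is admissible in the relevant model. Its surface energy in $Z_\rho$ is at most the sum of the graph energies, since replacing two functions by their maximum and minimum preserves that sum. For a.e. $\rho$, the new surface on $\partial Z_\rho$ lies in $W\cap\partial Z_\rho$ up to a null set, and this set has area $w'(\rho)$. ∎

At $\mathcal H$-a.e. point of $K$, the multiplicity of $\mu$ is twice the Lebesgue density of $A$. The sets $W$ and $U^\sigma$, $\sigma\in S$, are disjoint subsets of $A$, and each has density $1/2$ on its reduced boundary. Hence, in $Z_3$,
$$\mathcal H\llcorner(K\cap\partial^*W)+\sum_{\sigma\in S}\mathcal H\llcorner(K\cap\operatorname{graph}f^\sigma)\le\mu.\tag{4.1}$$

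**Lemma 4.3.** *There is $b_0>0$ such that, if $b\le b_0$, then $|W\cap Z_2|\le C\epsilon^{n/(n-1)}$.*

*Proof.* Apply Lemma 4.2 with $g^\sigma=\hat f^\sigma$ and $\tilde u^\sigma=v^\sigma$. By (2.3) and $1\le|N_n|+|N'|^2$,
$$\mu(Z_\rho)\le m|D_\rho|+C(\epsilon+w'(\rho)).\tag{4.2}$$
In $Z_3$, the part of $\partial^*W$ outside $K$ lies on the graphs over $D_3\setminus G$. So (4.1) gives
$$P(W;Z_\rho)\le\mu(Z_\rho)-m|G\cap D_\rho|+C|D_3\setminus G|\le C(\epsilon+w'(\rho)).$$
By the isoperimetric inequality, $w^{(n-1)/n}\le C_2(\epsilon+w')$ a.e., with $C_2$ independent of $b$.

If $w(2)^{(n-1)/n}>2C_2\epsilon$, then $w^{(n-1)/n}\le2C_2w'$ on $(2,3)$. This gives $w(3)\ge(2nC_2)^{-n}$, which contradicts $w(3)\le Cb$ for small $b$. ∎

## 5. Improvement of the excess

Put $c_1=1/(2L^2)$ and $c_0=c_1/R$. In adapted coordinates at $(x,r,\nu)$, the ball $B(x,c_0r)$ becomes an ellipsoid lying between $B_{c_1}$ and $B_{1/2}$. Fix $\beta<c_0/2$ with $RL\beta\le\min\{b_0,c_1/2\}$. For Section 8 we also take $\beta$ small in terms of $n$.

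A triple $(x,r,\nu)$ with $x\in K$, $B(x,r)\subset\Omega$ and $r\le r_1$ is *flat* if
$$K\cap B(x,r)\subset\{z:|(z-x)\cdot\nu|\le\beta r\}$$
and at least one of the two remaining caps is material. It is *one-sided* or *two-sided* according to the number of material caps.

For a two-sided triple, let $a^\pm$ be the $L^2$ projections of $u$ onto the rigid motions on $B(x\pm r\nu/2,r/4)$. Define the jump and the void fraction by
$$j(x,r,\nu)=|a^+(x)-a^-(x)|,\qquad V(x,r)=r^{-n}|B(x,c_0r)\setminus A|.$$
A flat triple is *$\epsilon$-good* if $E(x,r,\nu)\le\epsilon$, $\omega(r)\le\epsilon^2$ and, in the two-sided case, $j(x,r,\nu)\ge\epsilon^{-3}r^{1/2}$.

**Proposition 5.1.** *There are $\theta\in(0,c_0/2)$ and $\epsilon_*\in(0,\theta^2)$ such that the following holds for almost-minimizers with any gauge. If $(x,r,\nu)$ is $\epsilon$-good and $\epsilon\le\epsilon_*$, there is a flat triple $(x,\hat r,\hat\nu)$ with $|\hat\nu-\nu|\le C\sqrt\epsilon$ and $E(x,\hat r,\hat\nu)\le\hat\epsilon$, as follows.*

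**(a)** *If the triple is one-sided, or $V(x,r)\le\theta\sqrt\epsilon$, then $\hat r=\theta r$ and $\hat\epsilon=\theta^{4\gamma}\epsilon$. The number of material sides is unchanged.*

**(b)** *If it is two-sided and $\theta\sqrt\epsilon<V(x,r)\le\theta^2$, then $\hat r=\theta r$ and $\hat\epsilon=\theta^{-1/4}\epsilon$. The new triple is two-sided, and $V(x,\hat r)\ge\theta^{-3/4}V(x,r)$.*

**(c)** *If it is two-sided and $V(x,r)>\theta^2$, then $\hat r=\theta^3r$ and $\hat\epsilon=\theta^{3-3n}\epsilon$. The new triple is one-sided.*

*Moreover:*

**(d)** *If the new triple is two-sided, then $|j(x,\hat r,\hat\nu)-j(x,r,\nu)|\le r^{1/2}$.*

**(e)** *If $p,q\in K\cap B(x,c_0r)$ and the open segment $(p,q)$ lies in a material component of $\Omega\setminus K$, then $|(p-q)\cdot\nu|\le\theta^4r$.*

In the Griffith model, cases (b) and (c) never occur.

*Proof.* Fix a small $\theta$. The constants $C$ below are independent of it. Suppose that the conclusion fails along a sequence with $\epsilon_k\to0$. In adapted coordinates we obtain configurations in $\mathcal M(C\epsilon_k^2)$ with $0\in K_k$ and excess at most $C\epsilon_k$. We may assume that the model, the set $S$ and the case (a), (b) or (c) are fixed. We use the objects of Section 4 with an index $k$.

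*Step 1: limits.* Let $c_k^\sigma$ be the mean of $\hat f_k^\sigma$ on $D_2$. By Lemma 3.2 and (K), for $\sigma\in S$,
$$f_k^\sigma\to c^\sigma\ \text{uniformly},\qquad\frac{f_k^\sigma-c_k^\sigma}{\sqrt{\epsilon_k}}\rightharpoonup h^\sigma\ \text{in }H^1(D_2),\qquad\frac{v_k^\sigma-a_k^\sigma}{\sqrt{\epsilon_k}}\rightharpoonup v^\sigma\ \text{in }H^1(Z_3).$$
Here the $c^\sigma$ are constants, and the limits have norm at most $C$. The first two statements also hold for $\hat f_k^\sigma$, with the same limits. In the Griffith model this uses
$$\int_{D_2}(f_k^+-f_k^-)=|W_k\cap Z_2|=o(\epsilon_k),$$
which also gives $c^+=c^-$ and $h^+=h^-$.

In the two-sided case, Korn's inequality on the caps of $B(x,r)$ lets us take for $a_k^\pm$ the transforms of the motions defining $j$. Then $\|a_k^+-a_k^-\|\ge c\epsilon_k^{-3}$, while $\mathcal E_k\le C\sqrt{\epsilon_k}$. So Lemma 4.1 gives, in all cases,
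$$\int_{Z_\rho}|N_n|\,d\mu_k\ge m|D_\rho|-C\epsilon_k^{7/6}.\tag{5.1}$$

Put $U^\sigma=\{\sigma(x_n-c^\sigma)>0\}$. By Lemma 4.3, $A_k\to\bigcup_{\sigma\in S}U^\sigma$ in $L^1(Z_2)$. By Lemma 2.2(1),
$$K_\infty\cap Z_2\subset\bigcup_{\sigma\in S}\{x_n=c^\sigma\}.\tag{5.2}$$
Since $0\in K_\infty$, one of the $c^\sigma$ is zero. Any compact subset of $Z_2$ strictly between the two planes is void for large $k$. Together with (5.2), this proves (e) for large $k$.

By Lemma 4.3, $w_k'/\epsilon_k\to0$ in $L^1(1,2)$. Let $\varpi$ be a weak limit on $Z_2$ of the measures
$$\epsilon_k^{-1}\sum_{\sigma\in S}\big(|e(v_k^\sigma)|^2+|\nabla\hat f_k^\sigma(x')|^2\big)\,dx.$$
Fix $\rho\in(1,2)$ such that $\varpi(\partial Z_\rho)=0$, Lemma 4.2 holds for all $k$, and $w_k'(\rho)=o(\epsilon_k)$.

Let $q(p)=\frac12D^2\varphi(e_n)[(p,0),(p,0)]$, where $\varphi=\lim\varphi_k$. This form is uniformly positive definite. Define
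$$X_k=\epsilon_k^{-1}\Big(\int_{Z_\rho}Q_k(e(u_k))+\int_{Z_\rho}\psi_k(N)\,d\mu_k\Big),$$
$$\mathcal I(h,v)=\sum_{\sigma\in S}\Big(\int_{D_\rho}q(\nabla h^\sigma)+\int_{Z_\rho\cap U^\sigma}Q(e(v^\sigma))\Big).$$

*Step 2: upper bound.* Let $\tilde h^\sigma\in h^\sigma+C_c^\infty(D_1)$ and $\tilde v^\sigma\in v^\sigma+C_c^\infty(Z_1)$, with $\tilde h^+=\tilde h^-$ in the Griffith model. We claim that
$$\limsup X_k\le\mathcal I(\tilde h,\tilde v).\tag{5.3}$$

Take smooth functions $\tilde h_i^\sigma\to\tilde h^\sigma$ in $H^1(D_2)$, the same for both signs in the Griffith model. Take cutoffs $\zeta\in C_c^\infty(D_\rho)$ and $\chi\in C_c^\infty(Z_\rho)$, equal to $1$ on $D_{\rho-s}$ and $Z_{\rho-s}$ respectively. Apply Lemma 4.2 with
$$g_k^\sigma=\zeta(c_k^\sigma+\sqrt{\epsilon_k}\,\tilde h_i^\sigma)+(1-\zeta)\hat f_k^\sigma,\qquad\tilde u_k^\sigma=\chi(a_k^\sigma+\sqrt{\epsilon_k}\,\tilde v^\sigma)+(1-\chi)v_k^\sigma.$$
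Since $g_k^\sigma\to c^\sigma$ uniformly, the sets $U^\sigma_{g_k}$ converge to $U^\sigma$. By (5.1),
$$X_k\le\epsilon_k^{-1}\big(F_k(Z_\rho)-m|D_\rho|\big)+o(1).$$
Use Taylor's formula on $D_{\rho-s}$. In the transition regions use (2.3) and the strong $L^2$ convergence given by Rellich's theorem. We obtain
$$\begin{aligned}\limsup X_k\le{}&\mathcal I(\tilde h_i,\tilde v)+C\varpi(\overline{Z_\rho}\setminus Z_{\rho-s})\\&+C\sum_\sigma\Big(\int_{D_\rho\setminus D_{\rho-s}}\big(|\nabla\tilde h_i^\sigma|^2+s^{-2}|\tilde h_i^\sigma-h^\sigma|^2\big)+\int_{Z_\rho\setminus Z_{\rho-s}}|e(v^\sigma)|^2\Big)\end{aligned}$$
for $s<\rho-1$. Letting $i\to\infty$ and then $s\to0$ proves (5.3).

*Step 3: lower bound and strong convergence.* Let $G_k'$ be the subset of $G_k$ on which $|\nabla f_k^\pm|\le\epsilon_k^{1/4}$. Then $|D_2\setminus G_k'|\to0$, so
$$p_k^\sigma:=1_{G_k'}\nabla f_k^\sigma/\sqrt{\epsilon_k}\rightharpoonup\nabla h^\sigma\quad\text{in }L^2(D_2).$$
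By (4.1), $\mu_k$ is the sum of the area measures of the graphs of $f_k^\sigma$ over $G_k'$, $\sigma\in S$, and a nonnegative remainder $\mu_k^*$. By (4.2), $\mu_k^*(Z_\rho)\to0$. Taylor's formula gives
$$X_k=\sum_{\sigma\in S}\Big(\int_{D_\rho}q(p_k^\sigma)+\frac1{\epsilon_k}\int_{Z_\rho\cap U_k^\sigma}Q(e(v_k^\sigma))\Big)+Y_k+o(1),$$
where
$$Y_k=\epsilon_k^{-1}\Big(\int_{Z_\rho}\psi_k\,d\mu_k^*+\int_{Z_\rho\cap W_k}Q_k(e(u_k))\Big)\ge0.$$
Hence $\liminf X_k\ge\mathcal I(h,v)$. Comparing with (5.3) for $(\tilde h,\tilde v)=(h,v)$, we find that $Y_k\to0$ and that
$$p_k^\sigma\to\nabla h^\sigma\ \text{ in }L^2(D_\rho),\qquad1_{U_k^\sigma}e(u_k)/\sqrt{\epsilon_k}\to1_{U^\sigma}e(v^\sigma)\ \text{ in }L^2(Z_\rho).$$

For general $(\tilde h,\tilde v)$, the comparison shows that $(h,v)$ minimizes $\mathcal I$. So $h^\sigma$ solves the constant-coefficient elliptic equation associated with $q$ in $D_1$. Likewise, $v^\sigma$ solves the elasticity system in $Z_1\cap U^\sigma$, with zero traction on the flat boundary. Therefore
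$$|\nabla h^\sigma|+|\nabla^2h^\sigma|\le C\ \text{ on }D_{1/2},\qquad|e(v^\sigma)|\le C\ \text{ on }Z_{1/2}\cap U^\sigma.$$

Fix one $\sigma\in S$, and let $\nu_k$ be the unit vector in the direction of $(-\sqrt{\epsilon_k}\nabla h^\sigma(0),1)$. The remainder $\mu_k^*$ contributes $o(\epsilon_k)$ to the excess in this direction, because $|N\wedge\nu_k|^2\le C(\psi_k(N)+\epsilon_k)$. By strong convergence, for $t\le1/2$,
$$\limsup\epsilon_k^{-1}E_k(0,t,\nu_k)\le Ct+C|\nabla h^+(0)-\nabla h^-(0)|^2.\tag{5.4}$$
The last term is absent if $m=1$.

*Step 4: the gap.* Let $m=2$ and $d_k=f_k^+-f_k^-\ge0$. In $L^2(D_1)$, this function is within $o(\sqrt{\epsilon_k})$ of
$$\bar d_k=c_k^+-c_k^-+\sqrt{\epsilon_k}(h^+-h^-),$$
which solves the equation associated with $q$. By the mean value property, adding a constant $o(\sqrt{\epsilon_k})$ makes $\bar d_k$ nonnegative on $D_{3/4}$. Do so, and put $\delta_k=\bar d_k(0)$. Then $\delta_k\to c^+-c^-$.

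Harnack's inequality and the gradient estimate give
$$C^{-1}\delta_k\le\bar d_k\le C\delta_k\ \text{ on }D_{1/2},\qquad\sqrt{\epsilon_k}\,|\nabla h^+(0)-\nabla h^-(0)|\le C\delta_k.\tag{5.5}$$
The void in $Z_2$ is the region between the envelopes minus $W_k$. Write $V_k$ for $V(x,r)$. Since $b\le c_1/2$, Lemma 4.3 and (5.5) give
$$C^{-1}\delta_k-o(\sqrt{\epsilon_k})\le V_k\le C\delta_k+o(\sqrt{\epsilon_k}).\tag{5.6}$$

*Step 5: conclusion.* In cases (a) and (b), let $\hat\nu$ be the unit normal corresponding to $\nu_k$ in the original coordinates. Returning to those coordinates changes radii and excesses by bounded factors.

In case (a), all $c^\sigma$ vanish, by (5.6) when $m=2$. By (5.2), the new triple is flat and has the same material sides. By (5.4)–(5.6), its excess is at most $C\theta\epsilon_k\le\theta^{4\gamma}\epsilon_k$.

In case (b), $|c^\pm|\le C\theta^2$, so the new triple is flat and two-sided. By (5.4), its excess is at most $C\epsilon_k\le\theta^{-1/4}\epsilon_k$. The image of $B(x,c_0\theta r)$ contains the whole region between the envelopes over $D_{c_1\theta/2}$. Hence
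$$V(x,\theta r)\ge c\theta^{-n}\Big(\int_{D_{c_1\theta/2}}d_k-|W_k\cap Z_2|\Big)\ge c\theta^{-1}V_k-o(\sqrt{\epsilon_k})\ge\theta^{-3/4}V_k.$$
The last step uses $V_k>\theta\sqrt{\epsilon_k}$.

In case (c), $c^+-c^-\ge\theta^2/C$. The image of $B(x,\theta^3r)$ therefore meets only the limiting plane through the origin, which has material on one side and void on the other. Take $\hat\nu=\nu$. The excess bound follows from the inclusion of the balls.

Finally, in the two-sided cases (a) and (b), the balls defining the new jump are mapped into $U_k^\pm$ for large $k$. There $\|u_k-a_k^\pm\|_{L^2}\to0$, which gives (d). All conclusions thus hold for large $k$, a contradiction. ∎

## 6. Proof of Theorem 2

In this section $\omega(r)=\Lambda r^\alpha$.

**Proposition 6.1.** *There is $\epsilon_0>0$ with the following property. Let $x\in K$. Suppose that for every $z\in K\cap B(x,r)$ the triple $(z,r,\nu)$ is $\epsilon_0$-good, with $j(z,r,\nu)\ge2\epsilon_0^{-3}r^{1/2}$ if it is two-sided. Then $B(x,r/R)$ is regular.*

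*Proof. Iteration.* Fix such a point $z$. Starting from $(s_0,\nu_0)=(r,\nu)$ and $\epsilon_0$, apply Proposition 5.1 repeatedly to obtain $s_i,\nu_i,\epsilon_i$. We check that the process never stops.

A step of type (b) increases $V/\sqrt\epsilon$, so it is followed by (b) or (c). After (c), only (a) occurs. Suppose that the first step of type (b) has index $I$, and that $l$ such steps have been made. Then
$$\theta^2\ge V(z,s_{I+l-1})\ge\theta^{-3(l-1)/4}\,\theta\sqrt{\epsilon_I}.$$
Thus $\sqrt{\epsilon_I}\le\theta^{3l/4}$, and so
$$\epsilon_{I+l}=\theta^{-l/4}\epsilon_I\le\theta^{l/2}\sqrt{\epsilon_I}.$$
Step (c) occurs at most once. Therefore, in all cases,
$$\epsilon_0(s_i/r)^{4\gamma}\le\epsilon_i\le C\epsilon_0^{1/2}(s_i/r)^{2\gamma}.\tag{6.1}$$

For small $\epsilon_0$, this gives $\epsilon_i\le\epsilon_*$. It also gives $\omega(s_i)\le\epsilon_i^2$, since $8\gamma\le\alpha$. While the triples are two-sided, (d) and $12\gamma\le1/2$ give
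$$j(z,s_i,\nu_i)\ge(2\epsilon_0^{-3}-4)r^{1/2}\ge\epsilon_0^{-3}r^{1/2}\ge\epsilon_i^{-3}s_i^{1/2}.$$
So each triple is $\epsilon_i$-good, and the iteration continues.

By (6.1), the $\nu_i$ converge to a vector $\nu(z)$, and
$$|\nu_i-\nu|\le C\epsilon_0^{1/4},\qquad E(z,s,\nu(z))\le C\epsilon_0^{1/2}(s/r)^{2\gamma}\quad(0<s\le r).\tag{6.2}$$

*The graphs.* Use orthonormal coordinates with $x=0$ and $\nu=e_n$, rescaled so that $r=R$. By (6.2), $E(z,s,e_n)\le C\epsilon_0^{1/2}\le\delta_0$ for all $z\in K\cap B_R$ and $s\le R$. Thus $G=D_3$, and both graphs of Lemma 3.2 lie in $K$.

For $z=(y,f^\pm(y))$, let $P_y$ be the slope of the plane $\nu(z)^\perp$. By (6.2),
$$\int_{D_3\cap D_s(y)}|\nabla f^\pm-P_y|^2\le C\epsilon_0^{1/2}s^{n-1+2\gamma}\qquad(s\le6).$$
Campanato's criterion gives $[\nabla f^\pm]_{C^{0,\gamma}}\le C\epsilon_0^{1/4}\le1$.

*The region between the graphs.* A point between the graphs that is not in $K$ lies on an open vertical segment $(p,q)$ that misses $K$, with $p,q\in K$. We have $|p-q|\le2\beta r<c_0r$. In the iteration at $p$, choose $i$ with $c_0s_{i+1}\le|p-q|<c_0s_i$. Then
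$$|(p-q)\cdot\nu_i|\ge\tfrac12c_0\theta^3s_i>\theta^4s_i.$$
By (e), the segment is void.

Hence $A\cap Z_3=\bigcup_{\sigma\in S}U^\sigma$ up to a null set. The measure $\mu$ vanishes on open void sets, so $K\cap Z_3$ is the union of the graphs of $f^\sigma$, $\sigma\in S$. After reversing $e_n$ if necessary, this is the definition of a regular ball. ∎

*Proof of Theorem 2.* Rescale so that $x=0$, $r=1$ and $\nu=e_n$. Consider any sequence satisfying the hypotheses with $\varepsilon_k\to0$ and with rescaled gauges tending to zero. By (2.1) and Hölder's inequality in the slab, $e(u_k)\to0$ in $L^1(B_1)$. By Lemma 2.2(1), at least one side is material.

If both sides are material, let $a_k^\pm$ be the motions defining $j(0,1,e_n)$, and put $d_k=a_k^+-a_k^-$. Then $u_k-a_k^\pm\to0$ in $H^1_{\rm loc}(B_1\cap\{\pm x_n>0\})$. Lemma 2.2(2), with $M=\{x_n=0\}$, shows that $\liminf\|d_k\|>0$. This holds for every such sequence. So there is a constant $c_*>0$ such that $\|d\|\ge c_*$ whenever $\varepsilon$ and the gauge are small.

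We claim that
$$E_k(0,3/4,e_n)\to0.\tag{6.3}$$
Use adapted coordinates at $(z,1/4,e_n)$, where $z$ is any point of $\overline{B_{3/4}}\cap\{x_n=0\}$. Then (3.1) holds with $b_k\to0$. For $\sigma\in S$, (K) extends $u_k$ from $Z_3\cap\{\sigma x_n>b_k\}$ to a function whose strain tends to zero in $L^2(Z_3)$.

In $Z_2$ use the material $\bigcup_{\sigma\in S}\{\sigma x_n>0\}$ with these extensions. The new lateral surface has area at most $Cb_k$, so $F_k(Z_2)\le m|D_2|+o(1)$. Lemma 4.1 gives $\int_{Z_2}|N_n|\,d\mu_k\ge m|D_2|-o(1)$. By (2.3), the excess in $Z_2$ tends to zero. A finite covering proves (6.3).

We next choose $\Pi$. In the one-sided case take $\Pi=\emptyset$. Otherwise write $d(z)=Mz+b$ with $M$ skew, and let $|M|$ be its operator norm.

* If $|M|\le|b|/2$, take $\Pi=\emptyset$.
* Otherwise $|M|\ge c_*/3$. There is a 2-plane invariant under $M$ on which $M$ acts as $|M|$ times a rotation. Let $\Pi$ be the zero set of the projection of $d$ onto this 2-plane.

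In both cases,
$$|d(z)|\ge\tfrac13c_*\min\{1,\operatorname{dist}(z,\Pi)\}\qquad\text{on }B_1.$$

Fix $s\le\tau/2$ with $c_*\tau/6\ge3\epsilon_0^{-3}s^{1/2}$. Let $z\in K\cap B_{1/2}$ satisfy $\operatorname{dist}(z,\Pi)\ge\tau$, and let $y\in K\cap B(z,s)$. Along any sequence as above, and uniformly in $y$ and $z$, the triple $(y,s,e_n)$ is eventually flat and its excess tends to zero. In the two-sided case, $j(y,s,e_n)=|d(y)|+o(1)$.

So Proposition 6.1 applies to $B(z,s)$ once $\varepsilon$ and the gauge are small in terms of $\tau$. The theorem follows with $c=s/R$. ∎

## 7. Proof of Theorem 1

**Lemma 7.1.** *There are $c_2,r_2>0$ such that every ball $B(x,r)\subset\Omega$ with $x\in K$ and $r\le r_2$ contains a regular ball of radius at least $c_2r$.*

*Proof.* By (2.1), within a ball of radius $t$, the $\tau t$-neighbourhood of an $(n-2)$-plane has $\mu$-measure at most $C\tau t^{n-1}$. Fix $\tau$ so small that such a neighbourhood cannot contain $K\cap B(z,t/2)$ for $z\in K$. It then suffices to find a sub-ball of comparable radius that satisfies the hypotheses of Theorem 2 with $\varepsilon=\varepsilon(\tau)$.

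For $\eta\in(0,1/2)$ put
$$I(z,t)=t^{1-n}\int_{B(z,t)\cap\{\operatorname{dist}(\cdot,K)>\eta t\}}|e(u)|^2.$$
A point at distance $d$ from $K$ contributes only when $d<t<d/\eta$. By Fubini's theorem and (2.1),
$$\int_{B(x,r/4)}\int_0^{r/4}I(z,t)\,\frac{dt}t\,d\mu(z)\le C\log(1/\eta)\,r^{n-1}.$$
Hence $I(z,t)\le\eta$ for some $z\in K\cap B(x,r/4)$ and some $t\in[c(\eta)r,r/4]$.

We claim that if $\eta$ is small and $\omega(t)\le\eta$, then $B(z,t)$ contains a suitable ball of radius at least $\eta t$. If not, take counterexamples with $\eta\to0$, rescaled to $B_1$. Then $0\in K_\infty$ and $e(u_k)\to0$ in $L^2_{\rm loc}(B_1\setminus K_\infty)$.

If $B_{1/2}\setminus K_\infty$ were connected, Korn's inequality and Lemma 2.2 would give $0\notin K_\infty$. So it has a component $O$ with $0<|O|<|B_{1/2}|$. This set has finite perimeter, and $\partial^*O\cap B_{1/2}$ is a subset of $K_\infty$ of positive area.

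At $\mathcal H$-a.e. point $p$ of that subset, $K_\infty\setminus\partial^*O$ has density zero. Since $K_\infty$ is Ahlfors regular, $K_\infty\cap B(p,2s)$ lies within $o(s)$ of the tangent plane to $\partial^*O$ at $p$. Fix a small $s$ for which this distance is less than $\varepsilon s/4$, and choose $p_k\in K_k$ with $p_k\to p$. For large $k$, the ball $B(p_k,s)$ satisfies the hypotheses of Theorem 2, a contradiction. ∎

Let $\Sigma_s$ be $K$ minus the union of the regular balls with radius in $[s,r_1/5]$. Then $\Sigma\subset\Sigma_s$. Fix a compact set $H\subset\Omega$, and put
$$Y=\Sigma_s\cap H,\qquad M(r)=\mu(\{\operatorname{dist}(\cdot,Y)<r\}).$$

Let $r\ge s/c_2$ be small in terms of $H$. Take a maximal $2r$-separated set $x_1,\dots,x_l$ in $Y$. By (2.1), $M(r)$ is comparable to $lr^{n-1}$. Each of the disjoint balls $B(x_i,r)$ contains a ball of radius $c_2r$ that is centred on $K$ and misses $Y$. Therefore
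$$M(r)-M(c_2r/2)\ge c\,lr^{n-1}\ge cM(r).$$
Iterating gives $M(s)\le C_Hs^\delta$, where $\delta>0$ depends only on $n,\lambda,\alpha,\mathcal N$. Consequently
$$\{\operatorname{dist}(\cdot,\Sigma_s\cap H)<s\}\ \text{ is covered by }C_Hs^{\delta+1-n}\text{ balls of radius }3s.\tag{7.1}$$
This proves $\dim_H\Sigma\le n-1-\delta$.

Suppose now that $u$ is in equilibrium. Then it solves the elasticity system in $A\setminus K$. In the cylinder of a regular ball, each material side can be perturbed separately without adding surface energy. So $u$ is traction-free on each graph.

Let $x$ lie in a compact set $H'\subset\operatorname{int}H$, let $s$ be small, and suppose that $\operatorname{dist}(x,\Sigma_s)\ge s$. Then either $B(x,s)$ misses $K$, or $x\in B(z,2t)$ for a regular ball $B(z,t)$ with $s\le t\le r_1/5$. In both cases (E) and (2.1) give $|e(u)(x)|^2\le C/s$ for a.e. such $x$. By (7.1) and (2.1),
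$$\int_{H'\cap\{|e(u)|^2>C/s\}}|e(u)|^2\le C_Hs^\delta.$$
Integrating in $s$ gives $e(u)\in L^p(H')$ for $p<2+2\delta$. ∎

## 8. Proof of Theorem 3

The displacement is in equilibrium, because competitors with $A'=A$ preserve the volume. If $\partial^*A\cap\Omega=\emptyset$, each component of $\Omega$ is either void or carries a local Griffith minimizer, and Theorem 1 applies.

Otherwise, fix two distinct points $x_1,x_2\in\partial^*A\cap\Omega$ such that
$$\int_{B(x_i,s)}|e(u)|^2+\mu(B(x_i,s)\setminus\partial^*A)=o(s^{n-1}).\tag{8.1}$$
This holds at $\mathcal H$-a.e. point of $\partial^*A\cap\Omega$. Any small ball stays away from one of the two points, so we may restore the volume of a competitor near that point. We show that this can be done at cost $Cr^{n-1+\alpha/n}$ for competitors in balls of radius $r$.

*Step 1: a gauge tending to zero.* Fix a small $t>0$. Blow up at $x_i$ at scale $s$, with $\nu_A(x_i)=e_n$. Below, $o(1)$ refers to $s\to0$.

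In $P=(-1,1)^{n-1}\times(-1,-t)$, both $\mathcal H(J_u)$ and $\|e(u)\|_{L^2}$ are $o(1)$. By (S), Korn's inequality and Sobolev extension, there is $v\in H^1((-1,1)^n)$ with $\|e(v)\|_{L^2}=o(1)$ such that
$$X=(P\cap\{u\ne v\})\cup\big((A\triangle\{x_n<0\})\cap(-1,1)^n\big)$$
has volume $o(1)$. Choose $\rho\in(1/2,1)$ such that the box $Y=(-\rho,\rho)^{n-1}\times(-2t\rho,2t\rho)$ satisfies $\mathcal H(X\cap\partial Y)=o(1)$.

For $|l|\le t$, replace the configuration in $Y$ by the material $\{x_n<l\}$ with displacement $v$. The new surface on $\partial Y$ lies in $X\cup\{|x_n|\le t\}$. The old and new interfaces inside $Y$ have the same energy up to $o(1)$. So the cost is at most $Ct+o(1)$. The change of volume is $l(2\rho)^{n-1}+o(1)$, which takes every value in $[-t/2,t/2]$.

A competitor in a ball of radius $r$ changes the volume by at most $|B_1|r^n$. Taking $s=(2|B_1|/t)^{1/n}r$, we restore the volume at cost $Ct^{1/n}r^{n-1}$, provided $r$ is small in terms of $t$. Hence $(A,u)$ is an almost-minimizer in the void model with some gauge. Lemma 2.1 and Proposition 5.1 therefore apply.

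*Step 2: an $L^2$ bound.* We claim that for all small $s$ there is a rigid motion $a$ with
$$\int_{A\cap B(x_i,s)}|u-a|^2\le Cs^{n+1}.\tag{8.2}$$

Put $\nu=\nu_A(x_i)$. By (8.1) and (2.1), $E(x_i,r,\nu)\to0$, and $K\cap B(x_i,r)$ lies within $o(r)$ of the tangent plane. So, for some small $r$, the triple $(z,t,\nu)$ is one-sided and $\epsilon_*$-good for all $z\in K\cap B(x_i,r)$ and all $t\in[\theta r,r]$.

Apply Proposition 5.1(a) repeatedly, always with $\epsilon=\epsilon_*$. It follows that for every such $z$ and every $t\le r$, the ball $B(z,t)$ is flat and one-sided in some direction. Let $P(z,t)$ be its material cap. Korn's inequality gives a rigid motion $a_{z,t}$ with
$$\int_{P(z,t)}|u-a_{z,t}|^2\le Ct^{n+1},\qquad\text{and}\qquad|(A\cap B(z,t))\setminus P(z,t)|\le C(n)\beta t^n.$$

Let $O\subset B(z,t)$ be a material ball missing $K$, or another such cap, of radius at least $t/4$. Since $\beta$ is small, at least half of $O$ lies in $P(z,t)$. The rigid motion given by Korn's inequality on $O$ therefore differs from $a_{z,t}$ by at most $Ct^{1/2}$ on $B(z,t)$.

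Let $p\in B(x_i,s)\setminus K$ be a material point, let $d=\operatorname{dist}(p,K)$, and let $z\in K$ be a nearest point. Apply the last observation along the chain
$$B(p,d)\subset B(z,2d)\subset\dots\subset B(z,2^kd)\subset B(x_i,4s),\qquad s\le2^kd<2s.$$
Summing the geometric series gives $\int_{B(p,d)}|u-a|^2\le Csd^n$ with $a=a_{x_i,4s}$. Vitali's covering lemma yields (8.2).

*Step 3: a power gauge.* Choose a vector field $\Xi\in C_c^\infty(B_1;\mathbb R^n)$ with $\int_{\nu^\perp}\Xi\cdot\nu\,d\mathcal H=1$. For small $|t|$ define
$$\Phi(x)=x+ts\,\Xi\Big(\frac{x-x_i}s\Big),\qquad A_t=\Phi^{-1}(A),\qquad u_t=1_{A_t}\Big(a+D\Phi^T\big((u-a)\circ\Phi\big)\Big).$$
In $A_t\setminus\Phi^{-1}(K)$,
$$e(u_t)=D\Phi^T\big(e(u)\circ\Phi\big)D\Phi+\sum_l\big((u-a)_l\circ\Phi\big)D^2\Phi_l.$$
The full gradient of $u$ does not appear. By (8.2), the last term has $L^2$ norm at most $C|t|s^{(n-1)/2}$.

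The function $u_t$ is locally $H^1$ off the relatively closed set $\Phi^{-1}(K)$, which has finite area. By slicing, $(A_t,u_t)$ is a configuration. By (H3) and (2.1), its energy exceeds that of $(A,u)$ by at most
$$C\big(|t|+(|t|s)^\alpha\big)s^{n-1}.$$
Its volume depends continuously on $t$, and
$$|A_t|-|A|=-ts^n\big(1+o(1)+O(t)\big)\qquad(s\to0).$$

Take $s=r^{1-\alpha/n}$. Any volume change of size at most $|B_1|r^n$ is obtained with $|t|\le Cr^\alpha$, and then $|t|s\le Cr$. The cost is at most
$$Cr^\alpha s^{n-1}=Cr^{n-1+\alpha/n}.$$
Thus $(A,u)$ is an almost-minimizer with gauge $Cr^{\alpha/n}$, and Theorem 1 applies. ∎

## References

* [ADM] G. Acosta, R. Durán, M. A. Muschietti, *Solutions of the divergence operator on John domains*, Adv. Math. 206 (2006).
* [ADN] S. Agmon, A. Douglis, L. Nirenberg, *Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II*, Comm. Pure Appl. Math. 17 (1964).
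* [AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
* [BIL] J.-F. Babadjian, F. Iurlano, A. Lemenant, *Partial regularity for the crack set minimizing the two-dimensional Griffith energy*, J. Eur. Math. Soc. 24 (2022).
* [Bo] E. Bombieri, *Regularity theory for almost minimal currents*, Arch. Ration. Mech. Anal. 78 (1982).
* [CC] A. Chambolle, V. Crismale, *Existence of strong solutions to the Dirichlet problem for the Griffith energy*, Calc. Var. PDE 58 (2019).
* [CCI] A. Chambolle, S. Conti, F. Iurlano, *Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy*, J. Math. Pures Appl. 128 (2019).
* [CCS] F. Cagnetti, A. Chambolle, L. Scardia, *Korn and Poincaré–Korn inequalities for functions with a small jump set*, Math. Ann. 383 (2022).
* [CF] V. Crismale, M. Friedrich, *Equilibrium configurations for epitaxially strained films and material voids in three-dimensional linear elasticity*, Arch. Ration. Mech. Anal. 237 (2020).
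* [CK] L. Caffarelli, D. Kriventsov, *A free boundary problem related to thermal insulation*, Comm. PDE 41 (2016).
* [Da] G. David, *Singular Sets of Minimizers for the Mumford–Shah Functional*, Birkhäuser, 2005.
* [DCL] E. De Giorgi, M. Carriero, A. Leaci, *Existence theorem for a minimum problem with free discontinuity set*, Arch. Ration. Mech. Anal. 108 (1989).
* [DF] G. De Philippis, A. Figalli, *Higher integrability for minimizers of the Mumford–Shah functional*, Arch. Ration. Mech. Anal. 213 (2014).
* [DM] G. Dal Maso, *Generalised functions of bounded deformation*, J. Eur. Math. Soc. 15 (2013).
* [FFLM1] I. Fonseca, N. Fusco, G. Leoni, M. Morini, *Equilibrium configurations of epitaxially strained crystalline films: existence and regularity results*, Arch. Ration. Mech. Anal. 186 (2007).
* [FFLM2] I. Fonseca, N. Fusco, G. Leoni, V. Millot, *Material voids in elastic solids with anisotropic surface energies*, J. Math. Pures Appl. 96 (2011).
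* [FLS1] M. Friedrich, C. Labourie, K. Stinson, *An epsilon-regularity result for Griffith almost-minimizers in the plane*, arXiv:2310.07670.
* [FLS2] M. Friedrich, C. Labourie, K. Stinson, *Strong existence for free discontinuity problems in linear elasticity*, SIAM J. Math. Anal. 57 (2025).
* [FLS3] M. Friedrich, C. Labourie, K. Stinson, *Hausdorff dimension of the singular set for Griffith almost-minimizers in the plane*, arXiv:2510.08670.
* [KP] Sh. Kholmatov, P. Piovano, *Existence of minimizers for the SDRI model in $\mathbb R^n$: wetting and dewetting regimes with mismatch strain*, arXiv:2305.10304.
* [La] C. Labourie, *Uniform rectifiability of brittle fractures in linear elasticity*, arXiv:2602.20381.
* [LL1] C. Labourie, A. Lemenant, *Epsilon-regularity for Griffith almost-minimizers in any dimension under a separating condition*, Arch. Ration. Mech. Anal. 247 (2023).
* [LL2] C. Labourie, A. Lemenant, *Uniform concentration property for Griffith almost-minimizers*, arXiv:2312.03614.
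* [LLN] C. Labourie, A. Lemenant, M. Nahon, *Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula*, arXiv:2611.09562.
* [SS] R. Schoen, L. Simon, *A new proof of the regularity theorem for rectifiable currents which minimize parametric elliptic functionals*, Indiana Univ. Math. J. 31 (1982).
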